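# Log-free bounds for exponential sums over primes beyond the square-root barrier

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f=\Lambda$ or $\mu$, and write
$$S_f(\alpha)=\sum_{n\le x}f(n)e(n\alpha),\qquad \alpha=\frac aq+\frac\delta x,\quad (a,q)=1,\qquad B=q\max(1,|\delta|).$$
The notation $X\lesssim Y$ means $X\ll_\varepsilon x^\varepsilon Y$ for every $\varepsilon>0$. "Negligible" means $O(x^{-C})$ for every $C$.

### Previous results

Extending work of Ramaré and of Ramaré–Viswanadham, Srivastav [S] proved the log-free bounds
$$S_\Lambda(\alpha)\ll \frac q{\varphi(q)}\frac x{\sqrt B},\qquad S_\mu(\alpha)\ll\sqrt{\frac q{\varphi(q)}}\,\frac x{\sqrt B}, \tag{1}$$
with explicit constants, for $q\le x^{2/5-\eta}$ and $q|\delta|\le x^{1/5+\eta}$.

For $B\le x^{1/2}$, Kumchev [K] proved $S_\Lambda\lesssim x/\sqrt B+x^{11/20}B^{1/2}$. Maynard, Pandey and Radziwiłł [MPR] proved $S_\Lambda\lesssim x/\sqrt B+x^{19/24}$. Neither bound is log-free.

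In November 2026 Alpöge, with Claude, announced a formally verified proof of the generalized Riemann hypothesis (GRH): no Dirichlet $L$-function vanishes in $\Re s>1/2$. A written account is [L]. By Hardy–Littlewood and Baker–Harman [BH], GRH gives
$$|S_f(\alpha)-\mathcal M_f|\lesssim\sqrt{xB},\qquad \mathcal M_\Lambda=\frac{\mu(q)}{\varphi(q)}\int_0^xe(\delta u/x)\,du,\quad \mathcal M_\mu=0. \tag{2}$$
For $\Lambda$ the loss in (2) is $\log^2x$. So (1) is now known for $B\le x^{1/2}/\log^2x$ when $f=\Lambda$, and for $B\le x^{1/2-\varepsilon}$ when $f=\mu$.

This argument stops at $x^{1/2}$. For $P\ge x^{1/2}$, the large sieve bounds the number of fractions with $q\le P$ violating (1) only by $x^\varepsilon P^3/x$. That allows every denominator to be bad.

### New results

Results 1–4 quote GRH as a theorem. I have not checked its proof, and the reader may prefer to regard them as conditional. To my knowledge they are new even in that form.

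**Theorem 1.** Let $0<\varepsilon\le1/154$ and $x^{1/2}\le P\le x^{6/11}$. Outside a set of $O_\varepsilon(P^{15/4}x^{-3/2+4\varepsilon})$ fractions $a/q$ modulo 1, we have
$$S_f(\alpha)=\mathcal M_f+O_\varepsilon\big(x^{1-\varepsilon}/\sqrt P\big)\quad\text{for every }\delta\text{ with }B\le P .$$
In particular, let $P=x^{6/11-\eta}$ with $0<\eta\le1/22$. For all but $O_\eta(Px^{-2\eta})$ integers $q\le P$, the bounds (1) hold for **every** $a$ and **every** $|\delta|\le P/q$, with constants $1+o(1)$ and $o(1)$ respectively.

This follows from a large values estimate. Put
$$B_x(\alpha)=\min_{w\ge1}\max(w,x\|w\alpha\|)\le x^{1/2},\qquad \mathfrak m=\{\alpha:B_x(\alpha)>x^{2/7}\}.$$

**Theorem 2.** Let $V\ge x^{5/7+\varepsilon}$. A $1/x$-separated subset of $\mathfrak m$ on which $|S_f|\ge V$ has $\lesssim x^3V^{-7/2}$ points.

At $V=x^{3/4}$ this gives $x^{3/8}$, where Parseval gives $x^{1/2}$.

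**Corollary 3.** We have $\int_{\mathfrak m}|S_f|^4\lesssim x^{17/7}$. All but $O_\varepsilon(x^{3/7+\varepsilon})$ even integers up to $x$ are sums of two primes.

The previous exponent under GRH was $1/2$, due to Hardy and Littlewood (1924) and refined by Goldston; see also [F].

Without an exceptional set, I do not obtain a power saving over (2). I obtain only a logarithmic one.

**Proposition 4.** For $B\le x^{1/2}$,
$$S_\Lambda(\alpha)\ll\frac q{\varphi(q)}\frac xB+\sqrt{xB}\,\log x\,\log\frac{2\sqrt x}B .$$
Hence (1) holds for $\Lambda$ whenever $B\le x^{1/2}/(\log x\log\log x)$.

The last result is weaker than (2), but its proof uses no information about zeros.

**Theorem 5 (independent of GRH).** Put $c_\Lambda=1$ and $c_\mu=\varphi(q)/q$. For $B\le x^{1/2}$,
$$S_f(\alpha)\ll_\varepsilon c_f\frac q{\varphi(q)}\frac x{\sqrt B}+x^{3/5+\varepsilon}B^{3/8}.$$

This gives (1), with unspecified constants, for all $B\le x^{16/35-\eta}$. It also lowers the exponent $19/24$ of [MPR] to $63/80$. The complementary exponent $19/35$ occurs for Möbius sums in short intervals [U].

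**Sources of the methods.** Theorem 2 starts from Heath-Brown's identity and a count of Halász–Montgomery type. That count gains nothing when there are four variables of size $x^{1/4}$. The new step treats this case by counting three-term linear relations. Lemma 7 is modelled on the use of consecutive points in proofs of the Szemerédi–Trotter theorem.

Theorem 5 adapts the cubic trace method of Guth and Maynard [GM] to a weight with sparse Fourier transform. The logarithms are removed by combining weights of Barban–Vehov and Selberg type, as in [S], with the Green–Tao Fourier representation of smooth sieve weights.

## 2. Three elementary lemmas

We use the following standard fact.

**(L)** If the points of a plane lattice of determinant $D$ in a symmetric convex set of area $\mathcal A$ are not collinear, then there are $O(\mathcal A/D)$ of them.

**Lemma 6.** Let $W\ge1$.

1. $\#\{1\le w\le W:\|w\alpha\|\le W/x\}\ll W^2/x+W/B_x(\alpha)$.
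2. There are $O(1+W^2/x)$ reduced fractions with $q\le W$ and $|q\alpha-a|\le W/x$.
3. If $LM\asymp x$, then $\sum_{l\le L}\min(M,\|l\alpha\|^{-1})\lesssim L+x/B_x(\alpha)$.

*Proof.* The lattice $\{(w,x(w\alpha-k))\}$ has determinant $x$. Its shortest vector has sup norm $B_x(\alpha)$. So (L) gives parts 1 and 2.

Likewise, for $K\ge1$, the number of $l\le L$ with $\|l\alpha\|\le K/M$ is $O(L^2K/x+LK/B_x(\alpha))$. Multiply by $M/K$ and sum over dyadic $K$. ∎

**Lemma 7.** Let $\mathcal A\subset[1,M]$ be a set of $A\ge8$ integers, with $M\le x$. For $\gtrsim A^2$ pairs $(m_1,m_2)\in\mathcal A^2$ there are $m_3\in\mathcal A$ and integers $1\le u,v\le8M/A$ with
$$vm_1+um_2=(u+v)m_3 .$$

*Proof.* Fix $j\le A/8$. List the elements of $\mathcal A$ in each class modulo $j$ in increasing order. There are at least $A-2j\ge3A/4$ consecutive triples $m_1<m_3<m_2$. Their spans $m_2-m_1$ total at most $2Mj$, so at least $A/2$ of them have span at most $8Mj/A$.

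For these take $u=(m_3-m_1)/j$ and $v=(m_2-m_3)/j$. A given pair arises for at most $\tau(m_2-m_1)$ values of $j$. ∎

**Lemma 8.** Let $2/7\ge a_1\ge a_2\ge\dots\ge0$ have sum 1. Then one of the following holds:

- (a) some subsum lies in $[9/28,3/7]$;
- (b) $1/4\le1-a_2-a_3-a_4<9/28$.

*Proof.* Suppose (a) fails. Then every subsum is *light* (below $9/28$) or *heavy* (above $3/7$). Call $a_i$ *large* if $a_i>3/28$.

Adding a term that is not large to a light sum leaves it light. Since $27/28<1$, the large terms cannot be covered by three light sets. So there are at least four of them. Any three large terms are heavy, so any three or more have average above $1/7$. Hence there are at most six.

If there are six, some pair is heavy and the other four exceed $4/7$, which is impossible.

If there are five, then $a_2\ge a_3>1/7$, and one of $a_2+a_5$, $a_3+a_4$ is heavy. In the first case $a_1+a_4$ is heavy too. In the second case $a_1>3/14$, so $a_1+a_5$ is heavy too. Either way the total exceeds 1.

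So there are exactly four. Then $1-a_2-a_3-a_4$ is light. It is at least $a_1$, and hence at least $1/4$. ∎

## 3. Proof of Theorem 2

Split $S_f$ into ranges $X/2<n\le X$. We have $X/B_X(\alpha)\le x/B_x(\alpha)$, and a $1/x$-separated set is a union of $O(x/X)$ sets that are $1/X$-separated. After pigeonholing and renaming $X$ as $x$, it suffices to bound $R=|E|$, where $E$ is $1/x$-separated and
$$\Big|\sum_{x/2<n\le x}f(n)e(n\alpha)\Big|\ge V,\qquad x^{5/7}+\frac{x}{B_x(\alpha)}\le Vx^{-\varepsilon/2}\qquad(\alpha\in E). \tag{3}$$
We freely replace $E$ by subsets of size $\gtrsim R$. Put $B_0=V^2/x$ and $R_0=x^2/V^2$.

### Step 1. Non-concentration

This is the only use of GRH in the proof. We claim that, for $1\le w\le\min(W,x)$,
$$\#\{\alpha\in E:\|w\alpha\|\le W/x\}\lesssim W/B_0 . \tag{4}$$
Taking $W=B_x(\alpha)$ then shows that $B_x(\alpha)\gtrsim B_0$ on $E$.

We may assume $W\le x$. For $x/2<n\le x$ let $c_n=\mu(n)$ or $c_n=\Lambda(n)-\frac w{\varphi(w)}1_{(n,w)=1}$, according to $f$. Put $C(\alpha)=\sum c_ne(n\alpha)$. The subtracted term contributes
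$$\lesssim\sum_{d\mid w}\min(x/d,\|d\alpha\|^{-1})\lesssim x/B_x(\alpha),$$
so $|C|\ge V/2$ on $E$.

For $d\mid w$ and $\chi$ modulo $w/d$, GRH gives the standard bound
$$\sum_nc_{dn}\chi(n)n^{it}\ll_\gamma x^{1/2}\big(x(1+|t|)\big)^\gamma\qquad(\gamma>0).$$
For $\Lambda$, the polar terms cancel when $d=1$, and only powers of primes dividing $w$ occur when $d>1$.

For $0<\Delta\ll1$ let $\Psi(u)=e(\pm u)1_{[x\Delta/2,\,2x\Delta]}(u)$. Its Mellin transform satisfies $\int|\widetilde\Psi(it)|^2dt\ll1$ and $\widetilde\Psi(it)\ll x/|t|$. The Mellin–Plancherel formula gives
$$\int_\Delta^{2\Delta}\Big|\sum_nc_{dn}\chi(n)e(\pm dn\beta)\Big|^2\frac{d\beta}\beta\le\int_0^\infty\Big|\sum_nc_{dn}\chi(n)\Psi(dn\beta)\Big|^2\frac{d\beta}\beta\lesssim x .$$
By orthogonality,
$$\sum_{b\bmod w}|C(b/w+\beta)|^2=\sum_{d\mid w}\frac w{\varphi(w/d)}\sum_{\chi\bmod w/d}\Big|\sum_nc_{dn}\chi(n)e(dn\beta)\Big|^2 .$$
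So the integral of $|C|^2$ over $\{\|w\alpha\|\le2W/x\}$ is $\lesssim W$. The same holds for $|C'/x|^2$, by partial summation. Sobolev's inequality on intervals of length $1/x$ now gives $\sum|C(\alpha)|^2\lesssim xW$ over the points in (4). This proves (4).

### Step 2. An incidence problem

Put $\mu_0=\mu1_{[1,x^{1/10}]}$. On $[1,x]$, Heath-Brown's identity reads
$$\mu=\sum_{j=1}^{10}(-1)^{j-1}\binom{10}j\mu_0^{*j}*1^{*(j-1)},\qquad \Lambda=\mu*\log .$$
Split the variables dyadically. We may assume that one box $n_i\asymp x^{a_i}$, with $a_1\ge a_2\ge\cdots$ and $\sum a_i=1$, contributes $\gtrsim V$ at every point of $E$.

Variables with $a_i>3/28$ have coefficient $1$ or $\log$. Lemma 6(3) and (3) therefore force $a_1\le2/7$.

Let $M$ be $x$ raised to the subsum given by Lemma 8(a) or (b), and put $N=x/M$. The box sum is
$$\lesssim\sum_{m\asymp M}U(m\alpha),\qquad U(\beta)=\max_y\Big|\sum_{n\le y}b_ne(n\beta)\Big|,$$
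where $b_n\lesssim1$ is the convolution of the remaining factors, supported on $n\asymp N$.

By pigeonholing, there are $U_0$ and $A$, with $AU_0\gtrsim V$, such that each $\alpha\in E$ has a set $\mathcal A_\alpha$ of exactly $A$ integers $m\asymp M$ with $U(m\alpha)\ge U_0$.

Divide the circle into $\lceil N\rceil$ equal *cells*. Let $J$ be the number of cells containing a point $m\alpha$ with $m\in\mathcal A_\alpha$. The large sieve, with a binary decomposition of $[1,y]$, gives $JU_0^2\lesssim N^2$. Thus
$$J\lesssim A^2R_0/M^2. \tag{5}$$

Let $\mathcal F$ be a Fejér kernel of degree $\asymp M$ whose coefficients are at least $1/2$ at all our $m$. Put $G(n)=\sum_{\alpha\in E}\mathcal F(n\alpha)\ge0$. Since $\mathcal F(\theta)\ll M(1+M\|\theta\|)^{-2}$, estimate (4) gives
$$G(0)\ll RM,\qquad G(n)\lesssim MN/B_0=R_0\quad(0<|n|\ll N). \tag{6}$$

### Step 3. Case (a)

Here $x^{9/28}\le M\le x^{3/7}$, so $R_0\le Nx^{-\varepsilon}$. Lemma 6(3) gives $\sum_{1\le n\le N}G(n)\lesssim R(N+R_0)\ll RN$.

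Count pairs of points $m\alpha$, $m'\alpha'$ lying in a common cell. Cauchy–Schwarz gives a lower bound and a Fejér majorant gives an upper bound:
$$\frac{R^2M^2}{R_0}\lesssim\frac{(RA)^2}J\ll\frac1N\sum_{|n|\le N}G(n)^2\lesssim\frac{R^2M^2}N+R_0R .$$
Therefore $R\lesssim R_0^2/M^2\le x^3V^{-7/2}$, because $V\ge x^{5/7}$.

### Step 4. Case (b)

Put $M'=x^{a_2}\ge(x/M)^{1/3}$. Then
$$x^{1/4}\le M\le x^{9/28},\qquad x^{19/84}\le M'\le x^{2/7},\qquad M^3M'\ge x. \tag{7}$$

**A lower bound for $A$.** The sequence $b$ has a factor of length $M'$ with coefficient $1$ or $\log$. Hence $U(\beta)\lesssim N/M'+N/B_N(\beta)$.

If $B_N(m\alpha)\le Y$, then $m$ divides some $w\ll YM$ with $\|w\alpha\|\le YM/x$. By Lemma 6(1), there are $\lesssim(YM)^2/x+YM/B_0$ such $m$. Summing over dyadic $Y\le M'$ gives
$$V\lesssim\sum_{m\in\mathcal A_\alpha}U(m\alpha)\lesssim AN/M'+MM'+R_0 .$$
The last two terms are at most $x^{17/28}$. Therefore
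$$A\gtrsim VMM'/x. \tag{8}$$

**Degenerate pairs are rare.** Fix $\alpha\in E$. Call $(m_1,m_2)\in\mathcal A_\alpha^2$ *degenerate* if there are $\alpha'\in E$ and $m_1',m_2'\in\mathcal A_{\alpha'}$ with
$$\|m_i\alpha-m_i'\alpha'\|\le1/N\quad(i=1,2),\qquad m_1m_2'\ne m_2m_1' .$$
For such an $\alpha'$, consider the lattice of vectors $(m/M,\;m'/M,\;N(m\alpha-m'\alpha'-k))$. Its determinant is $x/M^3\ge x^{1/28}$. So its points in a fixed large cube lie in a plane, which they span.

If there are $n$ such points, then by (L) the lattice they generate has determinant $O(1/n)$. Take the cross product of a basis. Its three coordinates give an integer $w\ne0$ with
$$|w|\le W,\qquad \|w\alpha\|,\ \|w\alpha'\|\le W/x,\qquad W\asymp M^2/n .$$
For $n$ in a given dyadic range, Lemma 6(1) and (4) allow $\lesssim(W^2/x+W/B_0)\,W/B_0$ choices of $\alpha'$. Each accounts for at most $n^2$ pairs. So the number of degenerate pairs is
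$$\lesssim\frac{M^6}{xB_0}+\frac{M^4}{B_0^2}\lesssim A^2\Big(\frac{M^4}{B_0^2M'^2}+\frac{xM^2}{B_0^3M'^2}\Big)\ll A^2x^{-1/42}, \tag{9}$$
by (7), (8) and $B_0\ge x^{3/7}$.

**Other pairs nearly determine $\alpha$.** Let $(m_1,m_2)$ be non-degenerate, and write $m_i=gc_i$ with $(c_1,c_2)=1$. We claim that only $O(g^2)$ triples $(\alpha',m_1',m_2')$ give the same ordered pair of cells.

Indeed $m_i'=g'c_i$ for some $g'\asymp g$. With $\theta=g\alpha-g'\alpha'$, we have $c_i\theta=k_i+O(1/N)$ for integers $k_i$. The integer $c_2k_1-c_1k_2$ is $O(M/N)$, so it vanishes. Hence $c_1\mid k_1$ and $\|\theta\|\ll g/x$. For each $g'$ this confines $\alpha'$ to $g'$ arcs of length $O(1/x)$, which proves the claim.

**Many three-term relations.** Call a cell *popular* if it contains $m\alpha$ for at least $RA/4J$ pairs $(\alpha,m)$ with $m\in\mathcal A_\alpha$. For at least $R/2$ points $\alpha$, the set $\mathcal A\subset\mathcal A_\alpha$ of those $m$ with $m\alpha$ in a popular cell has size at least $A/2$.

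Fix $0<\gamma<1/100$. For each such $\alpha$, choose $s\ge1$ to maximize $s^\gamma|\mathcal A\cap s\mathbb Z|$, and put $\mathcal A'=\mathcal A\cap s\mathbb Z$. Then
$$|\mathcal A'|\gg Ax^{-\gamma},\qquad |\mathcal A'\cap st\mathbb Z|\le t^{-\gamma}|\mathcal A'|\quad(t\ge1).$$
By the divisor bound, only $\lesssim x^{-\gamma^2}|\mathcal A'|^2$ pairs from $\mathcal A'$ have greatest common divisor above $sx^\gamma$. By pigeonholing, we may assume that $s\asymp s_0$ for $\gtrsim R$ of these $\alpha$.

Apply Lemma 7 to $\mathcal A'/s$. Discard the pairs with large common divisor and, using (9), the degenerate pairs. There remain $\gtrsim|\mathcal A'|^2$ pairs for each $\alpha$.

By the preceding claim, we obtain $\gtrsim x^{-4\gamma}RA^2/s_0^2$ distinct pairs $(\beta_1,\beta_2)$ of cell centres. Each has a popular cell with centre $\beta_3$, and integers $u,v$, such that
$$\|v\beta_1+u\beta_2-(u+v)\beta_3\|\ll K/N,\qquad 1\le u,v\le K,\qquad K\asymp\frac{x^\gamma M}{s_0A}.$$

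Let $\mathcal N$ count tuples $(u,v,\beta_1,\beta_2,\alpha,m)$ with $\|v\beta_1+u\beta_2-(u+v)m\alpha\|\ll K/N$. Here $u,v\le K$, the $\beta_i$ are among the $J$ centres, $\alpha\in E$, and $m\asymp M$. Popularity gives
$$\mathcal N\gtrsim x^{-4\gamma}\frac{R^2A^3}{Js_0^2}. \tag{10}$$

**An upper bound for $\mathcal N$.** Put $h(n)=\sum_\beta e(n\beta)$, summed over the $J$ centres. Fejér majorants and (6) give
$$\mathcal N\ll\frac KN\sum_{u,v\le K}\ \sum_{|n|\le N/K}|h(un)h(vn)|\,G((u+v)n)\lesssim\frac{K^3J^2RM}N+\frac{K^2R_0}N\sum_{u\le K}\ \sum_{0<|n|\le N/K}|h(un)|^2 .$$
The last double sum is $\lesssim NJ$, by the divisor bound and Parseval.

Compare with (10), use (5), and let $\gamma$ be arbitrarily small. We get
$$R^2\lesssim\frac{M^4J^3R}{A^6N}+\frac{M^2R_0J^2}{A^5}\lesssim\frac{R_0^3R}{Mx}+\frac{R_0^3}{M^2A}.$$
By (7) and (8), $M^2A\gtrsim V$. Hence $R\lesssim x^{19/4}V^{-6}+x^3V^{-7/2}$. The second term dominates, since $V\ge x^{7/10}$. ∎

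## 4. Proofs of Theorem 1, Corollary 3 and Proposition 4

**Theorem 1.** Let $V=x^{1-\varepsilon}/\sqrt P\ge x^{5/7+\varepsilon}$. Let $E$ be a maximal $1/x$-separated subset of $\{\alpha\in\mathfrak m:|S_f(\alpha)|\ge V\}$. Call $a/q$ exceptional if $q\le P$ and $|q\alpha_0-a|\le2P/x$ for some $\alpha_0\in E$. By Theorem 2 and Lemma 6(2), there are $\lesssim x^3V^{-7/2}P^2/x$ such fractions, as required.

Suppose $a/q$ is not exceptional and $B\le P$. If $\alpha\in\mathfrak m$, then $|S_f(\alpha)|<V$ and $\mathcal M_f\lesssim x/B\le x^{5/7}$.

Otherwise some $a'/q'$ has $\max(q',x|q'\alpha-a'|)\le x^{2/7}$. Then $|aq'-a'q|\le2Px^{2/7}/x<1$. So the two fractions agree, $B\le x^{2/7}$, and (2) applies.

For the last assertion of the theorem, take $\varepsilon=\eta/8$. ∎

**Corollary 3.** By (2), $S_f\lesssim x^{3/4}$ on $\mathfrak m$. By Parseval, the set where $|S_f|\le x^{5/7+\varepsilon}$ contributes $\lesssim x^{17/7+2\varepsilon}$ to the fourth moment. Each higher dyadic level $V$ contributes $\lesssim x^2V^{1/2}\lesssim x^{19/8}$, by Theorem 2.

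The complement of $\mathfrak m$ has measure $O(x^{-3/7})$. So (2) gives $\int|S_\Lambda-\mathcal M_\Lambda|^2\lesssim x^{6/7}$ there. For $x/2<n\le x$, the usual singular series computation shows that these arcs contribute $\mathfrak S(n)n+O(x^{13/14+\varepsilon})$ to $\int S_\Lambda^2e(-n\alpha)\,d\alpha$.

Since $\mathfrak S(n)\gg1$ for even $n$, Bessel's inequality leaves $\lesssim x^{17/7-2}$ exceptions. Sum over dyadic $x$. ∎

**Proposition 4.** Let $\psi$ be a smooth bump of width $h\ge\sqrt x$, supported where $u\asymp y$ and centred at $u_0$. Put $\beta=\alpha-a/q$, $\ell=y/h+|\beta|h$, and
$$I(t)=\int\psi(u)e(\beta u)u^{-1/2+it}\,du .$$
The first and second derivative tests give $I(t)\ll\min(hy^{-1/2},|\beta|^{-1/2})\ll\sqrt{h/\ell}$. If $D=|t+2\pi\beta u_0|$ exceeds a large multiple of $\ell$, two integrations by parts give $I(t)\ll hy^{-1/2}(y/hD)^2$.

Gauss sums and the explicit formula now give
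$$\sum_n\Lambda(n)\psi(n)e(n\alpha)\ll\frac h{\varphi(q)(1+h|\beta|)^2}+\sqrt{q(y+|\beta|h^2)}\,\log x. \tag{11}$$

Decompose $1_{[0,x]}$ into such bumps, with $h$ dyadic and comparable to the distance from the nearer endpoint. The two leftover pieces contribute $O(\sqrt x\log x)$.

The bumps near $0$ have total error $O(\sqrt{xB}\log x)$ in (11). So does each of the $O(\log(2\sqrt x/B))$ bumps near $x$ with $h>B\sqrt x$.

For the other bumps near $x$, use instead a Dirichlet approximation with $q'\le h/\sqrt x$ and $|q'\alpha-a'|\le\sqrt x/h$. The errors are then $O(h^{1/2}x^{1/4}\log x)$, with sum $O(\sqrt{xB}\log x)$.

The first terms in (11) belonging to $a/q$ total $O(qx/\varphi(q)B)$. If $a'/q'\ne a/q$, then $\max(q',x|q'\alpha-a'|)\ge x/2B$. In that case the first term is $\lesssim B$, which is acceptable. ∎

## 5. Tools for Theorem 5

GRH is not used from here on.

Let $T\ge1$ and $Q=qT\le x^{O(1)}$. For $\xi=(\chi,t)$, with $\chi$ modulo $q$, write $\xi(n)=\chi(n)n^{it}$. These pairs form a group, with measure given by counting times Lebesgue measure. Let $\Omega_T=\{|t|\le T\}$.

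A *polynomial of length $N$* is a function $D(\xi)=N^{-1/2}\sum_{n\asymp N}a_n\xi(n)$ with $a_n\lesssim1$. We quote the mean value theorem [M, Theorem 6.4] and Huxley's large values theorem [IK, Theorem 9.18]:
$$\int_{\Omega_T}\Big|\sum_{n\le N}a_n\xi(n)\Big|^2\ll(Q+N)\sum|a_n|^2, \tag{12}$$
$$\operatorname{meas}\{\xi\in\Omega_T:|D(\xi)|^2>y\}\lesssim N/y+QN/y^3. \tag{13}$$
For $\mathcal R\subset\Omega_T$ of measure $R$, they imply
$$\int_{\mathcal R}|D|^2\lesssim N+\min\{Q,\ RQ^{1/2},\ (QNR^2)^{1/3}\}. \tag{14}$$

Let $w$ be real and smooth, supported in a fixed compact subset of $(0,\infty)$, with $w^{(j)}\ll_j1$. Write
$$K(\xi)=\sum_mw(m/M)\xi(m)=K_0(\xi)+K_1(\xi),\qquad K_0(\xi)=1_{\chi=\chi_0}\frac{\varphi(q)}q\int w(y/M)y^{it}dy .$$
The next lemma is the reflection principle of Huxley and Jutila.

**Lemma 9.** Fix $\gamma>0$ and put $H=x^\gamma Q/M$. On $\Omega_{4T}$, up to a negligible error,
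$$|K_1(\xi)|\lesssim M^{1/2}\int\Big|\sum_{h\le H}\xi(h)h^{-1/2+iu}\Big|\frac{du}{1+u^2}.$$
In particular $K_1\lesssim Q^{1/2}$, and $K_1$ is negligible if $H<1$.

*Proof.* For large $C$ we have $K_1=\frac1{2\pi i}\int_{(-C)}\widetilde w(s)M^sL(s-it,\chi)\,ds$. Write $L(s,\chi)=X(s)L(1-s,\bar\chi)$. In $-C\le\Re s\le1/2$ the factor $X$ is holomorphic and $\lesssim(q(1+|\Im s|))^{1/2-\Re s}$, also for imprimitive $\chi$.

The terms $h>H$ of the dual series are negligible. Move the remaining terms to $\Re s=1/2$. ∎

## 6. A truncated mean value estimate

**Proposition 10.** Let $L$ and $D$ be polynomials of lengths $N\le Q^{1/2}$ and $M\le Q$, and let $Y\ge Q^{1/4}$. Then
$$\int_{\Omega_T\cap\{|L|^2\le Y\}}|LD|^2\lesssim Q+MY+Q\Big(\frac{M+N^2}Y\Big)^{1/3}.$$

*Proof.* By (12) we may assume $Y\le N$. Let $0\le\phi\le1$ be a smooth function of $t/T$, equal to 1 on $\Omega_T$ and supported in $\Omega_{2T}$. Fix a small $\gamma>0$.

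**Reduction to an eigenvalue.** Expand $\omega=|L|^2$ as a sum over $n,n'$. Write $\omega=\omega^\flat+\omega^\sharp$, where $\omega^\flat$ contains the terms with $(n,n')>N/Y$. Möbius inversion gives
$$|\omega^\flat|\lesssim\sum_{N/Y<d\ll N}d^{-1}|L_d|^2\lesssim Y, \tag{15}$$
where $L_d$ is a polynomial of length $N/d$.

Choose $w\ge0$ with $w(m/M)\ge1$ on the support of $D$. For unit vectors $b$ put $D_b=\sum b_mw(m/M)^{1/2}\xi(m)$. Let $\lambda_0=1+MY/Q$. By (12) and (15), $\int\phi|\omega^\flat||D_b|^2\lesssim\lambda_0Q$. Put
$$\sigma=\phi\,(\omega1_{\omega\le Y}-\omega^\flat),\qquad \lambda Q=\max_b\int\sigma|D_b|^2 .$$
It suffices to show that $\lambda\ge x^\gamma\lambda_0$ implies $\lambda^3\lesssim x^{O(\gamma)}(M+N^2)/Y$.

A maximizing $b$ is an eigenvector, so $\lambda QD_b=K*(\sigma D_b)$. Put $\rho=\phi\,\omega1_{\lambda_0<\omega\le Y}$. Then
$$\int\rho|D_b|^2\ge\frac{\lambda Q}2,\qquad \int|\sigma||D_b|^2\le2\lambda Q,\qquad \int\rho\lesssim\frac Q{\lambda_0},\qquad \int(\rho^2+\sigma^2)\lesssim Q .$$
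Since $\int|K_0|\ll M$, we have $\int\rho|K_0*(\sigma D_b)|^2\lesssim Y^2M^2\lambda Q\le\lambda_0^2\lambda Q^3$. Hence $\int\rho|K_1*(\sigma D_b)|^2\gg\lambda^3Q^3$. Cauchy–Schwarz in $m$ gives
$$\lambda^3Q^3\ll\iiint\rho(\xi_1)\sigma(\xi_2)\sigma(\xi_3)\,K_1(\xi_1\bar\xi_2)K(\xi_2\bar\xi_3)K_1(\xi_3\bar\xi_1)=\mathcal T_0+\mathcal T_1,$$
where $\mathcal T_j$ has middle kernel $K_j$. For the rest of this proof, $\lesssim$ also absorbs $x^{O(\gamma)}$.

Lemma 9, (15) and (12) give
$$\int\sigma(\xi_2)^2|K_1(\xi_1\bar\xi_2)|^2d\xi_2\lesssim M(Q+N^2H)\lesssim Q(M+N^2).$$
By Schur's test, $\mathcal T_0\lesssim M\cdot(Q/\lambda_0)\cdot Q(M+N^2)\le Q^3(M+N^2)/Y$.

**Poisson summation.** For $g=(u,y)\in(\mathbb Z/q)^\times\times\mathbb R_{>0}$, put $\xi(g)=\chi(u)y^{it}$. Let $dg$ be $q^{-1}$ times counting measure times $dy/y$. Put $\widehat F(g)=Q^{-1/2}\int F(\xi)\xi(g)\,d\xi$. By Plancherel, $\|\widehat\rho\|_2,\|\widehat\sigma\|_2\lesssim1$.

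Up to a negligible error,
$$K_1(\xi)=M^{1+it}\sum_{0<|h|\le H}\int yw(y)\,\xi(g)\,e\big(h(u-My)/q\big)\,dg .$$
Insert this three times in $\mathcal T_1$. Write the three variables as $gg_1$, $gg_2$, $g$, and integrate over $g$. This produces a Ramanujan sum, bounded by $|c_q(k)|\le(k,q)$, and a rapidly decreasing Fourier integral. We obtain
$$\mathcal T_1\lesssim Q^{7/2}\,\mathcal B(|\widehat\rho|,|\widehat\sigma|,|\widehat\sigma|), \tag{16}$$
where
$$\mathcal B(F_1,F_2,F_3)=\frac T{H^3}\sum_{0<|h_i|\le H}\iint(h_1u_1+h_2u_2+h_3,\,q)\,F_1(g_1)F_2(g_2)F_3(g_2/g_1)\,dg_1\,dg_2 .$$
The integral is over $y_1,y_2\asymp1$ with $|h_1y_1+h_2y_2+h_3|\ll H/T$.

All our functions are invariant under $g\mapsto g^{-1}$. So normalizing a different variable permutes the arguments of $\mathcal B$, changing only the constants in these ranges. Norms below are taken over $y\asymp1$.

For fixed $g_1$ and $h_i$, the integral of the weight over $g_2$ is $\ll\frac H{T|h_2|}\sum_{d\mid q}(h_2,d)$. Hence $\mathcal B(F,1,1)\lesssim\|F\|_1$. By Cauchy–Schwarz,
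$$\mathcal B(F_1,F_2,1)\lesssim\|F_1\|_2\|F_2\|_2. \tag{17}$$

**Sparsity.** Let $\Phi=|\widehat{\phi\omega^\sharp}|$. By orthogonality, up to a negligible error,
$$\Phi(u,y)\lesssim Q^{1/2}\sum_{r/s}s^{-1}\,1\big[us\equiv r\ (q),\ |y-r/s|\le x^\gamma/T\big].$$
The sum is over reduced fractions with $(rs,q)=1$, $r\asymp s$ and $Y\ll s\ll N$.

Each of these sets has measure $\lesssim1/Q$. Distinct fractions with the same $u$ differ by $\gg q/N^2\ge1/T$. Therefore
$$\|\Phi\|_1\lesssim NQ^{-1/2},\qquad \|\Phi\|_2\lesssim1,\qquad \|\Phi\|_\infty\lesssim Z:=Q^{1/2}/Y .$$
We claim that
$$\mathcal B(\Phi,F,1)\lesssim NQ^{-1/2}\|F\|_1+H^{-1}\|F\|_2. \tag{18}$$

Restrict to $s\asymp S$, and put $k=h_1r+h_3s$, $l=h_2s\ne0$. Each pair $(k,l)$ occurs $\lesssim H$ times: choose $s\mid l$, then $h_3$, then a divisor $r$ of $k-h_3s\ne0$. So, with $X\asymp x^\gamma HS$, the contribution is
$$\lesssim\frac T{Q^{1/2}H^2S}\sum_{d\mid q}d\int Fn_d\,dg .$$
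Here $n_d(u,y)$ counts pairs with $0<|l|\le X$, $|k+ly|\le X/T$ and $d\mid k+lu$.

By (L), $n_d\ll X^2/dT$ unless these pairs are multiples of a single lattice vector. In that case $n_d\ge2j$ forces a solution with $X$ replaced by $X/j$. The set of $(u,y)$ for which such a solution exists has measure
$$\ll\sum_{l\le X/j}\frac{(l,d)}d\cdot\frac X{jT}\lesssim\frac{X^2}{j^2dT}.$$
Thus $\int Fn_d\lesssim X^2(dT)^{-1}\|F\|_1+X(dT)^{-1/2}\|F\|_2$, which proves (18).

**Conclusion.** Put $P=|\widehat\rho|$ and $P'=P1_{P>Z}$, so that $\|P'\|_1\lesssim1/Z$. By (18) and $Y\le N$,
$$\mathcal B(P,\Phi,\Phi)\lesssim Z\,\mathcal B(1,\Phi,\Phi)+Z\,\mathcal B(P',\Phi,1)\lesssim\frac{ZN^2}Q+\frac ZH+\frac N{Q^{1/2}}\ll\frac{M+N^2}{YQ^{1/2}} .$$
Finally, $\sigma=\phi\omega^\sharp-\phi\omega1_{\omega>Y}$. Applying (13) to $L^2$ gives
$$\operatorname{meas}\{\xi\in\Omega_{2T}:\omega>y\}\lesssim N^2/y^2\qquad(y\ge Q^{1/4}). \tag{19}$$
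So $|\widehat\sigma|$ differs from $\Phi$ by $\lesssim N^2/(YQ^{1/2})$. By (17), the bound for $\mathcal B(P,\Phi,\Phi)$ also holds with $|\widehat\sigma|$ in place of $\Phi$. Now (16) gives $\mathcal T_1\lesssim Q^3(M+N^2)/Y$. ∎

## 7. Products of polynomials

**Proposition 11.** Let $Q\ge x^{9/20}$ and $\lambda=\max(1,x^{1/5}Q^{-1/4})$. Let $F$ be a product of boundedly many polynomials of lengths $1\le N_i\le Q^{1/2}$, with $X=\prod N_i\le x$. Then
$$\int_{\Omega_T}|F|\lesssim X^{1/2}+Q\lambda^{1/2}.$$
If no subproduct of the lengths lies in $[Q,X/Q]$, then $X^{1/2}$ can be replaced by $x^{0.499}$ after removing a set of measure $\lesssim x^{0.016}$.

*Proof.* If the factors split into two groups with lengths both at least $Q$, or both at most $Q\lambda$, use Cauchy–Schwarz and (12). Otherwise every split has a *light* side, below $Q$, and a *heavy* side, above $Q\lambda$.

Call a factor *pivotal* if adding it to some light set makes that set heavy. Its length $N$ then exceeds $\lambda$. Moreover $F=LD_1D_2$, where $L$ is this factor and the $D_j$ have light lengths $M_j$.

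All pairs are light, so there are at least five pivotal factors. The shortest of them gives $(Q\lambda)^2<XN\le x^{6/5}$. Thus $Q\le x^{8/15}$ and $\lambda=x^{1/5}Q^{-1/4}\ge x^{1/15}$.

The set where $|L|\le1$ contributes $\lesssim Q$. For dyadic $y\ge1$, let $R$ be the measure of the set where $|L|^2\asymp y$, and let $I_y$ be the integral of $|F|$ over that set.

*Case 1: some pivotal length satisfies $N\le x^{1/6}$.* Put $\tau_j=(M_jR^2/Q^2)^{1/3}$. By (14), the integral of $|D_j|^2$ over the set is $\lesssim M_j+Q\min(1,\tau_j)$.

Multiply these two bounds. Use $\min(1,\tau)\le\tau^{1/2}$ in the cross terms and $\min(1,\tau)\le\tau^{1/4}$ in the last term. Since $M_j\le Q$ and $y^3R\lesssim Q+N^3$, we get
$$I_y^2\lesssim yM_1M_2+Q^2(1+NQ^{-1/3})(M_1M_2)^{1/12}\lesssim yM_1M_2+Q^2\lambda .$$
The last step uses $(M_1M_2)^{1/12}\le(x/Q\lambda)^{1/6}\le\lambda$ and $x^{17/72}Q^{-1/3}\le\lambda$.

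*Case 2: all pivotal lengths exceed $x^{1/6}$.* Then there are exactly five, say $N_1\ge\dots\ge N_5$. Take $N=N_3$ and $M_1=N_4N_5$. Let $D_2$ be the remaining product, which is light.

We have $M_1\le\min(N^2,M_2)$ and $M_1N^2\le x^{4/5}$. Put $Y=\lambda Q/M_1\ge Q^{1/4}$. Then $(M_1+N^2)/Y\ll\lambda^3$. By Proposition 10, the set where $|L|^2\le Y$ contributes $\lesssim Q\lambda^{1/2}$.

For $y\ge Y$, (19) gives $RQ^{1/2}\lesssim M_1x^{2/5}/Q\le M_1$. So $I_y^2\lesssim yM_1M_2$ by (14).

In both cases $yM_1M_2=Xy/N\lesssim X$, which proves the first claim. For the second, remove the set where $|L|^2>Nx^{-0.002}$. Since $N^8\ge Q$, (12) applied to $L^8$ shows that its measure is $\lesssim x^{0.016}$. ∎

## 8. Removing the logarithms

Put $\Theta(x,Q)=x^{-2/5}Q^{7/8}+x^{-1/2}Q$.

**Proposition 12.** Fix $W\in C_c^\infty(0,\infty)$ and $0<\varepsilon<10^{-3}$. Put $\eta=\varepsilon/1000$ and $z=x^\eta$. For $Q\le x^3$,
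$$\int_{\Omega_T}\sup_{x/z\le y\le x}\Big|\sum_n\frac{f(n)\xi(n)}nW(n/y)\Big|\,d\xi\ll c_f+x^{O(\varepsilon)}\Theta(x,Q).$$

*Proof.* **Decomposition.** Let $g$ be smooth, supported in $[-1,1]$, and equal to 1 on $[0,1/2]$. Put $\theta(d)=\mu(d)g(\log d/\log z)$ and $\nu=1*\theta$. Define $\nu_1$ in the same way from $ug(u)$.

The function $\nu'=\nu1_{n>1}$ vanishes up to $\sqrt z$. So in our range the Dirichlet inverse of $\nu$ is $G=\sum_{j\le2/\eta+1}(-\nu')^{*j}$. We have
$$\mu=\theta*G,\qquad \Lambda=(\nu\log-\nu_1\log z)*G,\qquad \sum_{(d,q)=1}\frac{|\theta(d)|}d\ll\frac{\varphi(q)}q\log x .$$
Treat the factor $\theta$ by the triangle inequality, and take a factor $\log x$ out of $\Lambda$. Apply a smooth dyadic partition to the other variables, all of which are at least 2. This gives products
$$F_{\mathbf j}=\prod_{i\le k}\sum_n\nu^{(i)}(n)\,w_{i,j_i}(n/N_i)\,\frac{\xi(n)}n,\qquad N_i=2^{j_i},\quad k\le3/\eta,$$
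with $\nu^{(i)}\in\{\nu,\nu_1\}$ and uniformly smooth weights $w_{i,j}$.

Remove $W$ by Mellin inversion. This enlarges $T$ by at most a factor $2z$. It now suffices to prove
$$\int_{\Omega_T}\max_s\Big|\sum_{j_1+\dots+j_k=s}F_{\mathbf j}\Big|\ll\frac1{\log x}+x^{O(\varepsilon)}\Theta(x,Q), \tag{20}$$
where $s$ ranges over $x/z^2\ll2^s\ll x$. Enlarging $T$ further, we may assume $Q\ge x^{16/35-\varepsilon}$.

**A log-free mean square.** Fourier inversion gives
$$\nu^{(i)}(n)=\int\psi(\tau)\prod_{p\mid n}\big(1-p^{-(1+i\tau)/\log z}\big)\,d\tau$$
with $\psi$ rapidly decreasing. Hence any convolution $h$ of at most $k$ of the $|\nu^{(i)}|$ is bounded by an average of multiplicative functions $h_A$. The average is over $A\ge1$, with rapidly decreasing weight, and
$$h_A(p^l)\ll l^k\min(1,A\log p/\log x).$$
By Euler products, $\sum_{n\le x^2}(h_A(n)+h_A(n)^2)/n\ll A^{O(1)}$. In particular $\sum_{n\le x^2}h(n)/n\ll1$.

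Let $z_l=z^{2^{-l}}$ for $l\ge0$, stopping at the first $z_l<2$. Let $\beta_l(n)=(\sum_{d\mid n}\rho_d)^2$ be the Selberg weight with $\rho_d$ supported on $d\le z_l$, $(d,q)=1$. Then $\rho_1=1$, $|\rho_d|\le1$, and
$$\frac{\varphi(q)}q\sum_{d,d'}\frac{\rho_d\rho_{d'}}{[d,d']}\le\frac1{\log z_l}.$$

Put $\varpi=\sum_l2^{-3l/2}\beta_l$. If $p$ is the least prime factor of $n\le x^2$, then $\varpi(n)\gg(\log p/\log x)^{3/2}$. Separating this prime in the Euler product gives
$$\sum_{2\le n\le x^2}\frac{h(n)^2}{n\varpi(n)}\ll\sum_{p\le x^2}\frac1p\Big(\frac{\log p}{\log x}\Big)^{1/2}\ll1. \tag{21}$$

By Lemma 9,
$$\frac1M\sum_n\varpi(n)w(n/M)\xi(n)\ll\frac{1_{\chi=\chi_0}}{(1+t^2)\log x}+\text{error},$$
where the error is $\lesssim z^2Q^{1/2}/M$, and is negligible if $M\ge z^3Q$.

Let $\mathcal E\subset\Omega_T$ and $M\ge z^3\min(Q,\,Q^{1/2}\operatorname{meas}\mathcal E)$. Duality and Schur's test give
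$$\int_{\mathcal E}\Big|\sum_{n\asymp M}\frac{a_n\xi(n)}n\Big|^2\ll\frac1{\log x}\sum_n\frac{|a_n|^2}{n\varpi(n)}. \tag{22}$$

**Long factors.** Put $\kappa=\varepsilon/10$ and $Q_1=Qx^{2\kappa}$. At most four lengths $N_i$ exceed $Q_1^{1/2}$.

Outside $\mathcal E_0=\{\chi=\chi_0,\ |t|\le z\}$, expand the divisor sum in each such factor and apply Lemma 9. At a cost $\lesssim z^{1/2}$, this replaces the normalized factor by an average of polynomials of length at most $z^2Q/N_i\le Q^{1/2}$.

Proposition 11, applied with $Q_1$, then gives
$$\int_{\Omega_T\setminus\mathcal E_0}|F_{\mathbf j}|\lesssim z^3\big(\Delta+\Theta(x,Q_1)\big). \tag{23}$$
Here $\Delta=x^{-\kappa/2}$ if some $N_i>Q_1^{1/2}$, and $\Delta=1$ otherwise. The set $\mathcal E_0$ contributes $\lesssim z$.

This bounds the left side of (20) by $x^{O(\varepsilon)}\Theta(x,Q)$, which suffices if the original $Q$ was at least $x^{16/35-2\varepsilon}$. It remains to prove the bound $O(1/\log x)$ when $Q=x^{16/35-\varepsilon}$.

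**Blocks.** Divide the range of each $j_i$ into intervals of length $\eta^2\log_2x$. This gives $O(1)$ blocks. Within a block, each subproduct of lengths varies by a factor at most $z^3$.

If the factors are split into two groups, a block sum has the form $\sum_rA_rB_{s-r}$. Uniformly in $s$, it is at most $(\sum|A_r|^2)^{1/2}(\sum|B_r|^2)^{1/2}$. So, by (21), its integral over $\mathcal E$ is $O(1/\log x)$ whenever (22) applies to both groups.

There are three kinds of block.

*(i) Some $N_i\ge x^{0.48}$.* By Lemma 9, only the $K_0$ terms of this factor matter. With $v=(1+i\tau)/\log z$, the factor is
$$\ll\frac{1_{\chi=\chi_0}}{1+t^2}\,\Big|\int\frac{\psi(\tau)}{\zeta(1+v)}\prod_{p\mid q}\frac{1-p^{-1}}{1-p^{-1-v}}\,d\tau\Big|\ll\frac{1_{\chi=\chi_0}}{(1+t^2)\log x}.$$
The other factors, summed absolutely over their indices, contribute $O(1)$.

*(ii) Some split has both lengths at least $Qx^\kappa$.* Apply (22) with $\mathcal E=\Omega_T$.

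*(iii) Neither holds.* Adding factors one at a time gives a split with both lengths at least $x^{0.255}$. By (22), any set of measure at most $x^{0.02}$ contributes $O(1/\log x)$.

For each $\mathbf j$, use (23) if there is a long factor. Otherwise use the second part of Proposition 11 with $Q_1$. In both cases $\int|F_{\mathbf j}|\ll x^{-\eta}$ outside a set of measure $\lesssim x^{0.016}$. There are only $(\log x)^{O(1)}$ vectors $\mathbf j$, so (20) follows. ∎

### Proof of Theorem 5

The claimed bound is $\gg x^{27/35}$, so errors $\lesssim x^{3/4}$ may be ignored. Smooth the cutoff at $x$ over length $x^{1/2}$. Decompose smoothly into dyadic scales $y\ge x^{3/4}$, and put $T_y=1+|\delta|y/x$.

By Mellin inversion, the piece at scale $y$ is
$$y\int\Xi(t)\sum_nf(n)e(an/q)\,n^{-1+it}W(n/y)\,dt$$
for a fixed $W$. The derivative tests give $\Xi(t)\ll T_y^{1/2}/(T_y+|t|)$, and the range $|t|>x^{2/3}$ is negligible.

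For $\Lambda$, restrict to $(n,q)=1$ and expand $e(an/q)$ in characters. The coefficients are at most $\sqrt q/\varphi(q)$. Proposition 12, applied on dyadic ranges of $t$, bounds the piece by
$$\ll\frac{\sqrt q}{\varphi(q)}\frac y{\sqrt{T_y}}\Big(c_f+x^{O(\varepsilon)}\Theta(y,qT_y)\Big). \tag{24}$$

For $\mu$, write $n=dn'$ with $d\mid q$ squarefree and $(n',q)=1$. The Gauss sums are now $c_\chi(d)=\sum_u\chi(u)e(du/q)$. They satisfy
$$|c_\chi(d)|\le\sqrt{qd},\qquad \sum_{d\mid q}\mu^2(d)\frac{|c_\chi(d)|}d\ll\sqrt q .$$
The first bound is Parseval. The second sum factors over $p^k\,\|\,q$. Its local factor is $p^{k/2}$ for a primitive component. Otherwise it is at most $1+p^{(k-1)/2}$, which is at most $p^{k/2}$ when $p\ge5$.

For $d\le y^\eta$, use the second bound together with the supremum in Proposition 12. For $y^\eta<d\le x^{1/4}$, use the first bound and Proposition 12 at scale $y/d$, noting that $d^{-1/2}\Theta(y/d,Q)\le\Theta(y,Q)$. Larger $d$ contribute $\lesssim x^{3/4}$ trivially. This gives (24) for $\mu$.

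Summing (24) over dyadic $y$ and renaming $\varepsilon$ proves the theorem. ∎

## References

- [BH] R. C. Baker and G. Harman, *Exponential sums formed with the Möbius function*, J. London Math. Soc. 43 (1991).
- [F] *Fourth moments of prime exponential sums and exceptional sets for sums and differences of primes*, arXiv:2610.26756.
- [GM] L. Guth and J. Maynard, *New large value estimates for Dirichlet polynomials*, arXiv:2405.20552.
- [IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, AMS, 2004.
- [K] A. V. Kumchev, *On Weyl sums over primes and almost primes*, Michigan Math. J. 54 (2006).
- [L] B. Liu, *On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet L-Functions*, arXiv:2611.38136.
- [M] H. L. Montgomery, *Topics in Multiplicative Number Theory*, Springer, 1971.
- [MPR] J. Maynard, M. Pandey and M. Radziwiłł, *Exponential sums over primes*, arXiv:2608.14777.
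- [S] P. Srivastav, *Log-free bounds on exponential sums over primes*, arXiv:2505.07803.
- [U] *Higher order uniformity of the primes and cancellation of the Möbius function in shorter intervals*, arXiv:2610.09567.
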